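\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\aut}{\operatorname{aut}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ev}{{\rm ev}}

\begin{document}

\title{Cohomological rigidity of Hamiltonian fibrations\\
and torus actions on Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X=G(k,n)$ be a complex Grassmannian with its standard symplectic
form. We prove that every Hamiltonian fibration with fibre $X$ has the
rational cohomology ring of a Grassmann bundle. We deduce that every
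Hamiltonian torus action on $X$ has the rational equivariant cohomology,
the moment polytope and the Duistermaat--Heckman measure of a linear
action. Moreover, $\Ham(X)$ and $PU(n)$ have the same image in the
rational homotopy groups of the monoid of self-equivalences of $X$.

The proof combines an identity in the cohomology of the space of
pseudoholomorphic lines with the invertibility of Seidel's operator
\cite{Seidel}.
\end{abstract}

\section{Introduction}

For $X=G(k,n)$ the Grassmannian of $k$-planes in $\C^n$, the cohomology
ring is described by a single polynomial identity. Set $m=n-k$, denote by
$\mathcal S$ and $\mathcal Q$ the tautological and quotient bundles, and
let $P(z)=\sum c_i(\mathcal S^*)z^{k-i}$ and
$Q(z)=\sum c_j(\mathcal Q^*)z^{m-j}$. Borel's presentation is
$$P(z)Q(z)=z^n.$$
For the Grassmann bundle of a vector bundle $V$, one replaces $z^n$ by the
Chern polynomial of $V^*$, whose coefficients come from the base.

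In any fibration with fibre $X$ and trivial monodromy, $P$ and $Q$ extend
rationally to the total space, by a theorem of Blanchard \cite{Bl}. If $X$
is a projective space, the extensions can always be chosen so that their
product comes from the base. This fails for the other Grassmannians. For
example, the monoid $\aut(X)$ of self-maps homotopic to the identity has
rational homotopy of total dimension $11$ when $X=G(2,5)$, and Grassmann
bundles account for only four of these dimensions (see \ref{sec-appl}).

Now give $X$ the invariant symplectic form $\omega$ for which lines have
area one. It is a basic problem to compare the Hamiltonian group $\Ham(X)$
with its subgroup $PU(n)$. Gromov \cite{Gr} showed that they are homotopy
equivalent for the projective plane. In higher dimension, Reznikov
\cite{Rez} and K\c{e}dra and McDuff \cite{KM} obtained a lower bound: the
rational homology of $BPU(n)$ injects into that of $B\Ham(X)$. Much less
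is known in the other direction. Tolman \cite{Tol}, following Petrie,
asked how many different Hamiltonian actions a given symplectic manifold
can carry, and determined their equivariant cohomology in dimension six
when $b_2=1$. Later results of this type \cite{LT,GS,JT,Li} concern
manifolds whose fixed sets are minimal or almost minimal. For fibrations
over $S^2$, Branson \cite{Br} proved that one characteristic number, the
action--Maslov invariant, vanishes when the fibre is $G(2,4)$. To our
knowledge, the possible cohomology rings for a general Grassmannian were
not known, either for circle actions or for fibrations over $S^2$. In this
note we determine them for all torus actions and over all finite bases.

From now on $2\le k\le n-2$, and cohomology has rational coefficients. A
Hamiltonian fibration is a bundle with structure group $\Ham(X)$. Recall
that a torus action is GKM if its fixed points are isolated and the
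weights at each of them are pairwise independent. Our results are the
following.

\begin{theo}\label{main}
Let $E\to B$ be a Hamiltonian fibration with fibre $X$ over a connected
finite complex. There exist unique classes $P_i\in H^{2i}(E)$ and
$Q_j\in H^{2j}(E)$, extending $c_i(\mathcal S^*)$ and $c_j(\mathcal Q^*)$,
and $F_l\in H^{2l}(B)$, such that
$$(z^k+P_1z^{k-1}+\dots+P_k)(z^m+Q_1z^{m-1}+\dots+Q_m)
=z^n+F_2z^{n-2}+\dots+F_n.$$
This identity is a presentation of $H^*(E)$ as an algebra over $H^*(B)$.
\end{theo}

\begin{theo}\label{torus}
Consider an effective Hamiltonian action of a compact torus $T$ on $X$.
There exists a homomorphism $T\to PU(n)$ with finite kernel, such that the
given action and the resulting linear action have isomorphic equivariant
cohomology, as graded $H^*(BT)$-algebras. If both moment maps have mean
zero, then moreover:
\begin{itemize}
\item[(i)] the two actions have the same moment polytope and the same
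Duistermaat--Heckman measure;
\item[(ii)] there is a bijection between their fixed components which
preserves moment images, Morse indices and graded cohomology rings, as
well as the product of the weights at an isolated fixed point;
\item[(iii)] if the given action is GKM, the two actions have the same
weights at corresponding fixed points.
\end{itemize}
\end{theo}

\begin{theo}\label{homotopy}
The groups $\Ham(X)$ and $PU(n)$ have the same image in
$\pi_*(\aut(X))\otimes\Q$.
\end{theo}

In particular, each fixed component of a Hamiltonian torus action on $X$
has the rational cohomology ring of a product of Grassmannians, and the
moment polytope is a linear projection of the hypersimplex. We do not
prove that the action is conjugate to a linear one, and we determine the
individual weights only in the GKM case.

We construct the classes of Theorem \ref{main} by successive
approximation. The obstructions lie in a ring studied in Section 2. In
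Section 3 we show that they are killed by a derivation, by integrating
over the space of pseudoholomorphic lines in the fibres. Such parametrised
moduli spaces were used by L\^e and Ono \cite{LO}. Our obstruction is of
the secondary kind introduced by McDuff \cite{McD87} and recently
developed by Smith and Ward \cite{SW}. Exactly one class survives this
test, and it can be detected over $S^2$. We exclude it in Section 4,
following the idea of Lalonde, McDuff and Polterovich \cite{LMP,McD00}
that the invertibility of Seidel's operator constrains the cohomology of
the total space. Both computations are first order forms of the principle
that the spectrum of quantum cohomology is Lagrangian \cite{GK,HMT},
although we do not invoke this principle. Theorems \ref{torus} and
\ref{homotopy} are deduced in \ref{sec-appl}.

\section{Borel's presentation and its deformations}

\subsection{Common roots}

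A class in $H^{2j}$ will be said to have degree $j$. The variables $x,y,z$
have degree one, and polynomials are homogeneous for the total degree. We
write $N[x,y]=(N(x)-N(y))/(x-y)$ for the divided difference of a
polynomial $N$. We shall use the following standard property of symmetric
functions.

\begin{fact}\label{free}
Let $C$ be a graded ring and let $N\in C[z]$ be monic of degree $a+b$. The
universal $C$-algebra over which $N$ is the product of two monic
polynomials of degrees $a$ and $b$ is free over $C$. It has a basis whose
degrees are those of the Schubert classes of $G(a,a+b)$.
\end{fact}

Let $A=H^*(X)$. We introduce the rings over which $P$ and $Q$ acquire one
or two common roots:
$$A_1=A[x]/(P(x),Q(x)),\qquad A_2=A[x,y]/J.$$
Here $J$ is generated by the four symmetric polynomials
\begin{equation}\label{gens}
G_1=P[x,y],\quad G_2=P(x)+P(y),\quad G_3=Q[x,y],\quad G_4=Q(x)+Q(y).
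\end{equation}
Note that $J$ contains $P(x),P(y),Q(x),Q(y)$. We send $A[z]$ to $A_1$ by
$z\mapsto x$.

Put $\Delta=z-x$ if $r=1$, and $\Delta=(z-x)(z-y)$ if $r=2$. Over $A_r$ we
have $P=\Delta P^\circ$ and $Q=\Delta Q^\circ$, and Borel's relation
becomes $\Delta^2P^\circ Q^\circ=z^n$. Expand
$z^{2r}/\Delta^2=\sum_jg_jz^{-j}$. The coefficients of the remainder of
$z^n$ modulo $\Delta^2$ are obtained from $g_{n-2r+1},\dots,g_n$ by a
unitriangular transformation. Thus $\Delta^2$ divides $z^n$ over
$$C_1=\Q[x]/(x^{n-1}),\qquad
C_2=\Q[x,y]/(g_{n-3},g_{n-2},g_{n-1},g_n),$$
and $A_r$ is the universal $C_r$-algebra over which $z^n/\Delta^2$ factors
in degrees $k-r$ and $m-r$. In particular $A_r$ is free over $C_r$.

\begin{lemm}\label{syz}
(i) If $aP(x)+bQ(x)=0$ is a relation of degree at most $n-1$ in $A[x]$,
then $a=b=0$.

(ii) Every relation $\sum c_jG_j=0$ of degree at most $n-2$ in $A[x,y]$ is
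a combination of Koszul relations.
\end{lemm}

\begin{proof}
We treat $r=1,2$ together. Let $\mathcal P$ be the polynomial ring in the
roots of $\Delta$ and the coefficients of $P$ and $Q$. Let $\rho$ be the
sequence of the $n$ coefficients of $PQ-z^n$. It is regular, since $A$ is
finite dimensional. Let $G$ be the sequence $(P(x),Q(x))$ if $r=1$, and
the sequence \eqref{gens} if $r=2$. By Euclidean division, $G$ is part of
a system of coordinates of $\mathcal P$. In Koszul homology we therefore
have
$$H_1(G;\mathcal P/\rho)=
{\rm Tor}_1^{\mathcal P}(\mathcal P/G,\mathcal P/\rho)
=H_1(\rho;\mathcal P/G).$$
By Fact \ref{free}, $\mathcal P/G$ is free over the polynomial ring in the
roots of $\Delta$ and the coefficients of $P^\circ Q^\circ$. The first
$n-2r$ terms of $\rho$ eliminate these coefficients. Hence the last module
is a sum of copies of the first Koszul homology of
$(g_{n-2r+1},\dots,g_n)$ in $\Q[x]$ or $\Q[x,y]$, with degrees raised by
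non-negative integers.

If $r=1$, this homology vanishes in degrees less than $n$, because
$g_{n-1}=nx^{n-1}$ is non-zero. The Koszul relation between $P(x)$ and
$Q(x)$ has degree $n$, so (i) follows.

If $r=2$, we must check that $g_{n-2}$ is not a multiple of the non-zero
polynomial $g_{n-3}$. By symmetry we would have $g_{n-2}=c(x+y)g_{n-3}$.
Now $g_j(1,0)=j+1$ and $g_j(1,1)=\binom{j+3}{3}$. This gives
$c=\frac{n-1}{n-2}$ and $2c=\frac{n+1}{n-2}$, which is impossible for
$n\ge4$.
\end{proof}

\subsection{The derivation $D$ and the trace $\tau$}

There is a derivation $D:A\to A[y]/(P(y),Q(y))\simeq A_1$, of degree $-1$,
defined on the coefficients of $P$ and $Q$ by
$$DP(z)=P[z,y],\qquad DQ(z)=-Q[z,y].$$
Indeed, these are $P/(z-y)$ and $-Q/(z-y)$, so that $D(PQ)=0$. Its
$\Q[x]$-linear extension sends $P(x)$ and $Q(x)$ into $J$. It thus induces
a derivation
$$D:A_1\longrightarrow A_2.$$

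Let $x_1,\dots,x_k$ be the formal roots of $P$, and let $p_b\in A$ be
their power sums. For $f\in A[x]$ we set
$$\tau(f)=\sum_{i=1}^kx_if(x_i)\in A.$$
This is the coefficient of $z^{k-1}$ in the remainder of
$zf(z)\,\partial_zP$ modulo $P$. Since
$zQ\,\partial_zP=nz^n-zP\,\partial_zQ$ is divisible by $P$, the map $\tau$
factors through an $A$-linear map $\tau:A_1\to A$.

\begin{lemm}\label{euler}
The map $D:A\to A_1$ is injective in positive degrees. This also holds
when $k=1$ or $m=1$.
\end{lemm}

\begin{proof}
Expanding $DP/P=1/(z-y)$ in powers of $z^{-1}$, we get $Dp_b=-by^{b-1}$.
The derivation $\tau D$ of $A$ therefore sends $p_b$ to $-bp_b$. As the
$p_b$ generate $A$, it acts by $-j$ in degree $j$.
\end{proof}

\begin{prop}\label{kernel}
Let $f\in A_1$ have degree $\nu\le n-1$, and suppose that $Df=0$ in $A_2$.
If $\nu\le n-2$, then $f\in\Q x^\nu$. If $\nu=n-1$ and $\tau(f)=0$, then
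$f=0$.
\end{prop}

\begin{proof}
We first show that the kernel of $D$ has dimension at most one in each
degree $\nu\le n-1$. Denote with a prime the objects attached to
$G(k-1,n-2)$. We have $A_1/(x)=A'$ and $A_2/(x)=A_1'$, and $D$ reduces to
$D':A'\to A_1'$. Filter $A_1$ and $A_2$ by the powers of $x$. Since $A_1$
is free over $C_1$, the associated graded map is the composition
$$\gr A_1=C_1\otimes A'\xrightarrow{\ 1\otimes D'\ }C_1\otimes A_1'
\longrightarrow\gr A_2.$$
By Lemma \ref{euler}, the kernel of the first map is $C_1\otimes1$. It has
dimension one in degrees $0,\dots,n-2$, and vanishes in degree $n-1$.

The second map is surjective. Its source is free over
$C_1\otimes C_1'=\Q[x,y]/(x^{n-1},y^{n-3})$, and $A_2$ is free over $C_2$.
By Fact \ref{free} the two bases have the same degrees, with a single
element in degree zero. The two base rings have the following dimensions:
$$\begin{array}{c|ccc}
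\text{degree}&j\le n-4&n-3&n-2\\ \hline
C_1\otimes C_1'&j+1&n-3&n-3\\
C_2&j+1&n-3&\ge n-4
\end{array}$$
So the second map is injective in degrees at most $n-3$, and its kernel
has dimension at most one in degree $n-2$. Since $D$ has degree $-1$, this
proves our bound for $\gr D$, hence for $D$.

For $\nu\le n-2$, the element $x^\nu$ is non-zero and killed by $D$, and we
are done. In degree $n-1$, consider
$$W=\sum_{b=1}^{n-1}\frac{n-b}{b}\,x^{n-1-b}p_b .$$
Then $-DW=\sum_b(n-b)x^{n-1-b}y^{b-1}$ is the value at $y$ of the
polynomial $z^n/(z-x)^2\in C_1[z]$. It vanishes in $A_2$. It is now enough
to show that $\tau(W)\ne0$, for then $W$ spans the kernel. Symmetrising,
we find
$$\tau(W)=\sum_{\substack{a+b=n\\ a,b\geq 1}}c(a,b)\,p_ap_b,\qquad
c(a,b)=\frac{n^2}{2ab}-1.$$
The partition $(m,2,1^{k-2})$ of $n$ fits in the $k\times m$ rectangle. It
has exactly four rim hooks whose complement is a hook. Their sizes are
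$1,n-1,k,m$. In the Murnaghan--Nakayama rule, the first two contribute with
total sign $(-1)^{k-1}$, and the last two with total sign $(-1)^k$. The
coefficient of the corresponding Schur function in $\tau(W)$ is thus
$$2(-1)^{k-1}\big(c(1,n-1)-c(k,m)\big)
=(-1)^{k-1}n^2\Big(\frac1{n-1}-\frac1{km}\Big).$$
It is non-zero because $km-(n-1)=(k-1)(m-1)>0$.
\end{proof}

\section{Tautological classes of a Hamiltonian fibration}

Until further notice, $E\to B$ is a smooth Hamiltonian fibration over a
closed, oriented and simply connected manifold. We identify $X$ with the
fibre over a point $b_0$. Let $R$ and $H$ be the even cohomology rings of
$B$ and $E$. Since $X$ is K\"ahler and simply connected, $H^*(E)$ is free
over $H^*(B)$ on any lift of a basis of $A$ \cite{Bl}. In particular
$$R_{\ge\mu}H/R_{>\mu}H=R_\mu\otimes A.$$
We keep the letters $P$ and $Q$ for monic homogeneous lifts of these
polynomials to $H[z]$.

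\subsection{The space of lines}

The lines in $X$ are parametrised by the flag variety $L_0=Fl(k-1,k+1;n)$,
and the universal line is $U_0=Fl(k-1,k,k+1;n)$.

\begin{lemm}
There exist an oriented $S^2$-bundle $\pi:U\to L$ over a closed oriented
manifold, and a smooth map $\ev:U\to E$ covering a smooth map $L\to B$,
with the following property. The point $b_0$ is a regular value of
$L\to B$, and the diagram over $b_0$ is $L_0\leftarrow U_0\to X$, with its
complex orientations.
\end{lemm}

\begin{proof}
Choose a smooth family $(J_b)$ of compatible almost complex structures on
the fibres, such that $J_{b_0}$ is the standard one. Let $\mathcal M$ be
the space of pairs $(b,v)$, where $v$ is a $J_b$-holomorphic sphere in the
class of a line. This class has minimal positive area. Hence each $v$ is
simple, no bubbling occurs, and $\mathcal M/PSL_2(\C)$ is compact.

The structure $J_{b_0}$ is regular because $TX$ is globally generated. By
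parametric transversality for simple curves (see \cite[Chapters 3 and
6]{MS} and \cite{LO}), for a generic family with this value at $b_0$, the
space $\mathcal M$ is an oriented manifold. The group $PSL_2(\C)$ acts on
it freely and properly. Let $L$ be the quotient and $U$ the associated
sphere bundle. The assertions over $b_0$ follow from the regularity and
the integrability of $J_{b_0}$.
\end{proof}

We regard $H^*(U)$ as an $H$-algebra through $\ev^*$, and define
$$d=\pi^*\pi_*\ev^*:H\to H^{2*}(U),\qquad
\int=(-1)^{m-1}\ev_*:H^{2*}(U)\to H.$$
The map $d$ is $R$-linear of degree $-1$ and vanishes on $R$. The map
$\int$ is $H$-linear of degree $-(n-2)$. Both commute with restriction to
the fibres over $b_0$, since $b_0$ is a regular value.

Let $\psi$ be the Euler class of the vertical cotangent bundle of $\pi$,
and put $\xi=-\psi/2$. Then $\pi_*\xi=1$, and $\xi^2$ comes from $L$. Every
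class on $U$ can be written $\gamma=\gamma_0+\xi\,\pi^*\pi_*\gamma$, where
$\gamma_0$ comes from $L$. Multiplying two such expressions, we obtain
\begin{equation}\label{leibniz}
d(\gamma\delta)=\gamma\,d\delta+\delta\,d\gamma+\psi\,d\gamma\,d\delta
\qquad(\gamma,\delta\in H).
\end{equation}
We apply $d$ to polynomials coefficient by coefficient, and set
$$u=dP,\qquad w=-dQ,\qquad\theta=uw,\qquad\kappa=dP_2-P_1.$$

\subsection{Integrals on the standard fibre}

In this subsection $B$ is a point. Let $V_{k-1}\subset V_k\subset V_{k+1}$
be the universal flag on $U_0$, and put $\alpha=c_1(V_k/V_{k-1})$ and
$\beta=c_1(V_{k+1}/V_k)$. As $U_0$ is the fibre product of two projective
bundles over $X$, we have
$$H^*(U_0)=A[\alpha,\beta]/(P(\alpha),Q(\beta)).$$
In the basis $(\alpha^i\beta^j)_{i<k,\,j<m}$, the map $\int$ takes the
coefficient of $\alpha^{k-1}\beta^{m-1}$.

The polynomials $P/(z-\alpha)$ and $Q/(z-\beta)$ come from $L_0$. The
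classes $\alpha$ and $\beta$ have degrees $-1$ and $1$ on the fibres of
$\pi$. Hence
$$u(z)=P[z,\alpha],\qquad w(z)=Q[z,\beta],\qquad
\kappa=\alpha,\qquad\psi=\alpha-\beta.$$

\begin{lemm}\label{model}
Let $\epsilon\in\{0,1\}$.

(i) We have $\int\kappa^\epsilon\theta(y)u(x)=a_\epsilon$ and
$\int\kappa^\epsilon\theta(y)w(x)=b_\epsilon$, where
$$a_0=P[x,y],\quad b_0=Q[x,y],\quad a_1=xP[x,y]-P(x),\quad b_1=yQ[x,y].$$

(ii) For $f\in A[z]$, the image of $\int\kappa^\epsilon\theta(y)\,df(x)$ in
$A_2$ is $y^\epsilon Df$.
\end{lemm}

\begin{proof}
We have $\alpha u(y)=yu(y)-P(y)$ and $\beta w(y)=yw(y)-Q(y)$. By induction,
$\int\theta(y)\alpha^i\beta^j=y^{i+j}$ for $i<k$ and $j<m$. In other words,
to integrate a class against $\theta(y)$, one expands it in the above
basis and substitutes $\alpha=\beta=y$. This gives (i), using
$\alpha u(x)=xu(x)-P(x)$ for $a_1$, and $k\ge2$ for $b_1$.

Modulo $P(y)$ and $Q(y)$, this substitution is a ring homomorphism which
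kills $\psi$. By \eqref{leibniz}, its composition with $d$ is a derivation
on $A$. It agrees with $D$ on the coefficients of $P$ and $Q$, whence (ii).
\end{proof}

We will also need the identity
\begin{equation}\label{formal}
\big(a_\epsilon Q(x)-b_\epsilon P(x)\big)-(x\leftrightarrow y)=0,
\end{equation}
which holds for arbitrary polynomials $P$ and $Q$ over any commutative
ring. For $\epsilon=0$ it is clear. For $\epsilon=1$, observe that
$a_1=(yP(x)-xP(y))/(x-y)$ is symmetric. The left hand side is then
$a_1(Q(x)-Q(y))-Q[x,y](yP(x)-xP(y))$, which is zero.

\subsection{The constraint imposed by lines}

We return to a general base.

\begin{prop}\label{lines}
Let $\mu\ge1$, let $F\in R[z]$, and suppose that $\varphi=PQ-F$ belongs to
$R_{\ge\mu}H[z]$. Write its class in $R_\mu\otimes A[z]$ as
$\sum r_i\otimes f_i$, where $(r_i)$ is a basis of $R_\mu$. Then $Df_i=0$
in $A_2$ for all $i$.
\end{prop}

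\begin{proof}
By \eqref{leibniz}, $d\varphi=uQ-wP-\psi\theta$. For $\epsilon=0,1$,
consider
$$\Omega_\epsilon=\int\kappa^\epsilon
\big(\theta(y)\,d\varphi(x)-\theta(x)\,d\varphi(y)\big)\in H[x,y].$$
This element is antisymmetric in $x,y$, has degree $n-1+\epsilon$, and
belongs to $R_{\ge\mu}H[x,y]$. The two terms containing
$\psi\,\theta(x)\theta(y)$ cancel, so that
$$\Omega_\epsilon=\Big(Q(x)\int\kappa^\epsilon\theta(y)u(x)
-P(x)\int\kappa^\epsilon\theta(y)w(x)\Big)-(x\leftrightarrow y).$$
Define $G_j$, $a_\epsilon$ and $b_\epsilon$ in $H[x,y]$ by the same
formulas as before. By Lemma \ref{model}(i), the two integrals are
congruent to $a_\epsilon$ and $b_\epsilon$ modulo $R_{\ge1}$. Subtracting
\eqref{formal}, we see that $\Omega_\epsilon$ is a combination of the $G_j$
with coefficients in $R_{\ge1}H[x,y]$. The $G_j$ being symmetric, we may
take these coefficients antisymmetric. Therefore
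$$\Omega_\epsilon=(x-y)\eta,\qquad\eta=\sum_jc_jG_j,\qquad
c_j\in R_{\ge1}H[x,y].$$
The degree of $\eta$ is at most $n-1$. Moreover $\eta\in R_{\ge\mu}H[x,y]$,
because $x-y$ is monic in $x$.

Suppose that all the $c_j$ lie in $R_{\ge s}H[x,y]$, with $1\le s<\mu$.
Expand their classes in a basis of $R_s$. Each component is a relation
between the $G_j$ in $A[x,y]$, of degree at most $n-1-s\le n-2$. By Lemma
\ref{syz}(ii) it is a combination of Koszul relations, and these lift to
$H[x,y]$. After subtracting the lifts, the $c_j$ lie in $R_{>s}H[x,y]$ and
$\eta$ is unchanged. We may thus assume that $s=\mu$. It follows that the
class of $\Omega_\epsilon$ in $R_\mu\otimes A[x,y]$ belongs to
$R_\mu\otimes J$.

On the other hand, this class is
$$\sum_ir_i\otimes\int\kappa^\epsilon
\big(\theta(y)\,df_i(x)-\theta(x)\,df_i(y)\big),$$
the integrals being computed on the standard fibre. Let $\sigma$ be the
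involution of $A_2$ exchanging $x$ and $y$. Lemma \ref{model}(ii) yields
$$Df_i=\sigma(Df_i),\qquad y\,Df_i=x\,\sigma(Df_i).$$
So $Df_i$ is $\sigma$-invariant and killed by $x-y$. But $J$ is generated
by symmetric polynomials, hence $A_2$ is free over its ring of
$\sigma$-invariants, with basis $1,x-y$. We conclude that $Df_i=0$.
\end{proof}

\subsection{Construction of the classes}

Proposition \ref{lines} does not exclude the class $W$ found in the proof
of Proposition \ref{kernel}. For this we need the next statement, which is
established in Section 4.

\begin{prop}\label{sphere}
Let $B=S^2$, let $\lambda$ be the positive generator of $H^2(S^2;\Z)$, and
write $PQ=z^n+\lambda f$ with $f\in A[z]$. Then $\tau(f)=0$.
\end{prop}

Let us deduce Theorem \ref{main}. We first prove existence, for $B$ as
above. Start with any lifts $P,Q$ and with $F=z^n$. Suppose inductively
that $PQ-F\in R_{\ge\mu}H[z]$, where $1\le\mu\le n$. Define the $f_i$ as in
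Proposition \ref{lines}. They have degree $n-\mu$, and $Df_i=0$. If
$\mu=1$, we also have $\tau(f_i)=0$: indeed $H_2(B)$ is spanned by spheres,
and we can pull $E$ back to each of them. Proposition \ref{kernel} now
gives
$$f_i=c_iz^{n-\mu}+a_iP+b_iQ\quad\text{in }A[z],$$
with $c_i\in\Q$, and $c_i=0$ if $\mu=1$. The polynomials $a_i$ and $b_i$
have degrees $m-\mu$ and $k-\mu$. Lift them to $H[z]$, and replace
$(P,Q,F)$ by
$$\Big(P-\sum r_ib_i,\quad Q-\sum r_ia_i,\quad
F+\sum c_ir_iz^{n-\mu}\Big).$$
The new difference $PQ-F$ lies in $R_{>\mu}H[z]$. After the step $\mu=n$ it
vanishes for degree reasons. The polynomial $F$ has no term in $z^{n-1}$,
as required.

Now let $B$ be any connected finite complex. Since $B\Ham(X)$ is simply
connected, the fibration extends to a simply connected finite complex
$B'$, obtained by attaching $2$-cells to $B$. The double of a regular
neighbourhood of $B'$ in a large Euclidean space is a closed, oriented and
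simply connected manifold which retracts onto $B'$. Our fibration is
therefore induced from one over such a manifold, which may be taken
smooth. Existence follows by pull-back.

For uniqueness, suppose that two solutions agree modulo $R_{\ge\mu}$, with
$1\le\mu\le n$. Each component of their difference in a basis of $R_\mu$
gives a relation $aP+bQ=cz^{n-\mu}$ in $A[z]$, with $c\in\Q$, and $c=0$ if
$\mu=1$. For $\mu\ge2$ we have $x^{n-\mu}\ne0$ in $A_1$, so again $c=0$.
Lemma \ref{syz}(i) gives $a=b=0$. The two solutions thus agree modulo
$R_{>\mu}$, and by induction they are equal.

Finally, the $H^*(B)$-algebra presented by $PQ=F$ is free on a lift of a
basis of $A$, by Fact \ref{free}. So is $H^*(E)$, and the natural map
between them is an isomorphism. Theorem \ref{main} is proved.

\subsection{Applications to torus actions and homotopy groups}
\label{sec-appl}

\begin{proof}[Proof of Theorem \ref{torus}]
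Let $\Lambda=H^*(BT)$. Theorem \ref{main}, applied to large skeleta of
$BT$, shows that $H_T^*(X)$ is the $\Lambda$-algebra presented by $PQ=F$,
for some $F\in\Lambda[z]$. Let $t_1,\dots,t_n$ be the roots of $F$ in an
algebraic closure $K$ of the fraction field of $\Lambda$. Their sum is
zero.

Each $k$-subset $I$ of $\{1,\dots,n\}$ defines a homomorphism
$H^*_T(X)\to K$ of $\Lambda$-algebras, sending $P_1$ to
$-\sum_{i\in I}t_i$. By the localisation theorem \cite{AB}, it is the
restriction to some fixed point. The map $H^2_T(X;\Z)\to H^2(X;\Z)$ is
surjective, so $P_1$ differs from an integral class by an element of
$\Lambda$. Comparing two subsets which differ in one element, we see that
all the $t_i-t_j$ are characters of $T$. They define a homomorphism from
$T$ to the diagonal torus of $PU(n)$. The equivariant cohomology of this
linear action is presented by $PQ=\prod(z-t_i)=F$. This gives the required
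isomorphism, and it induces the identity on $A$.

(i) A $\Lambda$-linear form of degree $-km$ on $H_T^*(X)$ is determined by
its reduction to $A$. Our isomorphism therefore commutes with integration
over $X$. The equivariant symplectic class $\omega_T$ defined by the moment
map of mean zero is the unique lift of $[\omega]$ such that
$\int_X\omega_T^{km+1}=0$. So it is preserved too. The integrals of its
powers give the moments of the Duistermaat--Heckman measure, and the
support of this measure is the moment polytope. This proves (i). As the
given action is effective, the polytope has non-empty interior. Hence the
kernel of $T\to PU(n)$ is finite.

(ii) For both actions, the fixed components correspond to the
homomorphisms $H^*_T(X)\to K$. We obtain a bijection, which preserves moment
images because $\omega_T$ is preserved. Restrict to a circle in $T$ which
has the same fixed points as $T$ for both actions. Let $\Phi$ be its moment
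map, and write $H^*(BS^1)=\Q[s]$. For corresponding components $Z$ and
$Z'$, localisation gives a graded isomorphism
$$H^*(Z)[s,s^{-1}]\simeq H^*(Z')[s,s^{-1}].$$
Consider the equivariant classes of $X$ that vanish on all fixed components
on which $\Phi<\Phi(Z)$. By Kirwan's theory (see \cite{Kir} or
\cite[Section 2]{Tol}), their restrictions to $Z$ form exactly the set
$e_Z^-H^*(Z)[s]$, where $e_Z^-$ is the equivariant Euler class of the
negative normal bundle. Our isomorphism thus maps $e_Z^-H^*(Z)[s]$ onto
$e_{Z'}^-H^*(Z')[s]$. The lowest degree occurring in this set gives the
Morse index. Since $e_Z^-$ is invertible in $H^*(Z)[s,s^{-1}]$, the
elements which multiply this set into itself form the subring $H^*(Z)[s]$.
Hence $H^*(Z)[s]\simeq H^*(Z')[s]$ as graded $\Q[s]$-algebras, and
$H^*(Z)\simeq H^*(Z')$. Lastly, if $Z$ is a point, the integral of the
corresponding idempotent of $H^*_T(X)\otimes_\Lambda K$ is the inverse of
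the product of the weights.

(iii) By (ii) and unique factorisation in $\Lambda$, the weights of the two
actions at a fixed point $p$ are proportional in pairs. So the linear
action is GKM. Let $\chi$ be a weight of the given action at $p$, and
$\chi'$ the proportional weight of the linear action. Let $T'$ be the
identity component of their kernels. For each action, the component of
$X^{T'}$ through $p$ is a sphere containing one other fixed point $p'$. By
localisation for $T'$, this point is characterised by the fact that the
restrictions of $H_T^*(X)\otimes_\Lambda H^*(BT')$ to $p$ and to $p'$
coincide. It is therefore the same for both actions.

The difference of the moment images of $p'$ and $p$ is, up to a universal
sign, the weight multiplied by the area of the sphere. For the linear
action the sphere is a line. Thus $\chi'=N\chi$, where the area $N$ is a
positive integer. By (ii), the product of these integers over all weights
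at $p$ is $1$, so they are all equal to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{homotopy}]
We use the following result of Sullivan and Meier \cite{Su,Me}. Suppose
that the cohomology ring of a simply connected finite complex $Y$ is an
evenly graded complete intersection. Then $\pi_{2\mu}(\aut(Y))\otimes\Q$ and
$\pi_{2\mu-1}(\aut(Y))\otimes\Q$ are the parts of degree $-\mu$ of the
kernel and of the cokernel of its Jacobian matrix. The class of a fibration
over $S^{2\mu}$ is the first order deformation of the relations in the
cohomology of the total space.

For $X$, the Jacobian map is $(a,b)\mapsto aP+bQ$. The even homotopy groups
vanish rationally by Lemma \ref{syz}(i). The group
$\pi_{2\mu-1}(\aut(X))\otimes\Q$ is the part of degree $n-\mu$ of $A_1$. By
Theorem \ref{main}, the image of $\Ham(X)$ in it is zero for $\mu=1$, and
is contained in $\Q x^{n-\mu}$ for $2\le\mu\le n$. This line is reached by
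the Grassmann bundle of a rank $n$ vector bundle on $S^{2\mu}$ with
$c_\mu\ne0$.
\end{proof}

\begin{rema}
The Hilbert series of $A_1$ is $(1+t+\dots+t^{n-2})\binom{n-2}{k-1}_t$, so
Theorem \ref{homotopy} excludes most of the rational homotopy of $\aut(X)$.
For $G(2,5)$, the ranks of $\pi_1,\pi_3,\pi_5,\pi_7,\pi_9$ are $2,3,3,2,1$,
while the image of $\Ham(X)$ has ranks $0,1,1,1,1$.
\end{rema}

\section{Seidel's operator}

This section is devoted to Proposition \ref{sphere}. Let $E\to S^2$ be a
Hamiltonian fibration with fibre $i:X\to E$. A change of the lifts $P$ and
$Q$ does not affect the image of $f$ in $A_1$. We may therefore assume that
$h=P_1$ is an integral class.

The manifold $E$ is symplectic, for a coupling form plus a large multiple
of an area form on the base. Define its small quantum product by
$$(\gamma*\gamma',\gamma'')=\sum_{e\in H_2(E;\Z)}
\langle\gamma,\gamma',\gamma''\rangle_e\;q^{h\cdot e}\,t^{\lambda\cdot e}.$$
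It is commutative and associative \cite{FO}. Since $c_1(E)-nh$ is a
multiple of $\lambda$, the coefficient of each power of $t$ is a Laurent
polynomial in $q$, homogeneous when $q$ is given degree $n$. We recall the
following results from \cite{Seidel,LMP,McD00} (see also \cite[Chapter
11]{MS}).

\begin{fact}\label{seidel}
(i) No negative power of $t$ occurs. Modulo $t$, no negative power of $q$
occurs, and $i^*$ is a ring homomorphism onto $QH^*(X)$.

(ii) Seidel's operator $S$ on $A[q,q^{-1}]$, defined by
$$(Sa,b)=\sum_{\lambda\cdot e=1}
\langle i_*a,i_*b\rangle_e\;q^{h\cdot e},$$
is invertible.
\end{fact}

The operator $S$ is homogeneous; let $\ell$ be its degree. Recall also that
$QH^*(X)$ is presented by $P*Q=z^n-\varepsilon q$, for a sign $\varepsilon$
\cite{ST}. Modulo $t$, a quantum product on $E$ of degree less than $n$ is
the cup product. In degree $n$ the correction is a rational multiple of
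$q$, which can be computed on the fibre. Hence, in the algebra
$\mathcal H=H\otimes\C$ obtained by setting $t=0$ and $q=\varepsilon$, we
have
\begin{equation}\label{qrel}
P*Q=z^n-1+\lambda f.
\end{equation}
By the divisor axiom, $\lambda$ acts on $\mathcal H$ by cup product, so
$\mathcal H$ is free over $\C[\lambda]/(\lambda^2)$. The quotient
$\mathcal H/(\lambda)$ is presented by $P*Q=z^n-1$. It is reduced, and its
points are the sets $I$ of $k$ distinct $n$-th roots of unity. Thus
$\mathcal H$ is a product of copies of $\C[\lambda]/(\lambda^2)$ indexed by
these sets. Denote by $h_I+\lambda\dot h_I$ the components of $h$.

\begin{lemm}\label{constant}
We have $\dot h_I=\ell/n$ for every $I$.
\end{lemm}

\begin{proof}
We keep $q$ as a variable for the moment. For $\gamma\in H$, expand the
quantum multiplication by $\gamma$ as $\gamma_0+t\gamma_1+\cdots$. The
divisor axiom gives $h_1=q\partial_q\lambda_1$. Choose a graded linear
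splitting $H=A\oplus\lambda A$. In block form,
$$\gamma_0=\begin{pmatrix}\bar\gamma&0\\ \dot\gamma&\bar\gamma\end{pmatrix},
\qquad
\lambda_0=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
\lambda_1=\begin{pmatrix}M&S\\ *&*\end{pmatrix},$$
where $\bar\gamma$ is the quantum multiplication by $i^*\gamma$ on $X$. The
multiplications by $\gamma$ and $\lambda$ commute, so that
$[\gamma_0,\lambda_1]+[\gamma_1,\lambda_0]=0$. The upper right block shows
that $S$ commutes with every $\bar\gamma$. For $\gamma=h$, the upper left
block gives
$$S\dot h=q\partial_qS+[\bar h,M].$$
Let $\delta$ be the degree operator of $A$. The homogeneity of $S$ reads
$nq\partial_qS=\ell S-[\delta,S]$. Since $S$ is invertible, we obtain
$$\dot h=\frac\ell n-\frac1nS^{-1}[\delta,S]+[\bar h,S^{-1}M].$$

Now set $q=\varepsilon$, and let $e_I$ be the multiplication by the
idempotent of $\mathcal H/(\lambda)$ attached to $I$. This projector has
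rank one and commutes with $S$ and $\bar h$. Therefore
$\Tr(e_I\dot h)=\ell/n$. A change of the splitting of $\mathcal H$ modifies
$\dot h$ by a commutator with $\bar h$, which does not affect this trace.
For the splitting given by the idempotents of $\mathcal H$, the trace is
$\dot h_I$.
\end{proof}

It remains to compute $\dot h_I$ in terms of $f$. In the factor of
$\mathcal H$ indexed by $I$, the roots of $P$ are of the form
$\zeta+\lambda\dot\zeta$, with $\zeta\in I$. Equation \eqref{qrel} gives
$n\dot\zeta=-\zeta f(\zeta)$, where the coefficients of $f$ are evaluated at
$I$. As $h$ is the opposite of the sum of these roots, Lemma \ref{constant}
becomes
$$\sum_{\zeta\in I}\zeta f(\zeta)=\ell\qquad\text{for all }I.$$

Write the coefficients of $f$ as polynomials in $P_1,\dots,P_k$. They have
degree less than $n$, so these expressions remain valid in $QH^*(X)$. Then
$\sum_ix_if(x_i)$ is a polynomial of degree $n$ in $P_1,\dots,P_k$, whose
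value in $QH^*(X)$ is $\tau(f)+cq$ for some $c\in\Q$. We have just seen
that, for $q=\varepsilon$, it takes the value $\ell$ at every point of the
reduced algebra $\mathcal H/(\lambda)$. Hence $\tau(f)$ is a multiple of the
unit class. Since it has degree $n>0$, it is zero. This proves Proposition
\ref{sphere}.\qed

\end{document}
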